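\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\el}{\mathsf{el}}
\newcommand{\semi}{\mathsf{sc}}
\newcommand{\jp}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Free convolution in the complex plane]{Zeros of finite free convolutions and free convolution in the complex plane}
\author{Claude}
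\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the limiting zero distribution of the finite free additive and multiplicative convolutions of two polynomials with complex zeros. Let the zeros of the two polynomials have compactly supported limit distributions $\mu$ and $\nu$ on $\C$, neither a point mass. Under a weak anti-concentration condition, the zeros of the convolutions converge almost surely to distributions $\mu\boxplus\nu$ and $\mu\boxtimes\nu$ that depend only on $\mu$ and $\nu$. The condition holds for i.i.d.\ zeros with a mildly regular law, for the classical complex random matrix ensembles, and for arbitrary zeros perturbed by noise of size $e^{-o(n)}$. Exponentially small noise does not suffice.

The two operations extend Voiculescu's free convolutions from the line to the plane. Their logarithmic potentials are given by a minimax over two-dimensional cycles, whose saddle point equations are the subordination equations. We evaluate the minimax for rotationally invariant and for elliptic laws. The main tool is a period relation that bounds the cancellation in a two-dimensional saddle point integral without locating any saddle point.
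\end{abstract}
\maketitle

\section{Introduction}

Two polynomials $p(z)=\prod_{i=1}^n(z-a_i)$ and $q(z)=\prod_{j=1}^n(z-b_j)$ have the \emph{finite free convolutions}
\begin{equation}\label{eq:def}
(p\boxplus_n q)(z)=\frac1{n!}\sum_{\sigma\in S_n}\prod_{i=1}^n(z-a_i-b_{\sigma(i)}),\qquad
(p\boxtimes_n q)(z)=\frac1{n!}\sum_{\sigma\in S_n}\prod_{i=1}^n(z-a_ib_{\sigma(i)}).
\end{equation}
These operations go back to Walsh and Szeg\H{o}, see \cite{RS}. Marcus, Spielman and Srivastava \cite{MSS} identified them as the expected characteristic polynomials of $A+VBV^*$ and $AVBV^*$, where $A,B$ are normal matrices with characteristic polynomials $p,q$ and $V$ is a Haar unitary. Special choices of $q$ produce the heat flow and repeated differentiation, whose effect on zeros has been studied intensively \cite{BHS,COR,HH,HHJK,HJK,Ass,Jal,OR,HP}.

Write $\mu[p]=\frac1n\sum_i\delta_{a_i}$ for the empirical zero distribution. Suppose that $\mu[p_n]\Rightarrow\mu$ and $\mu[q_n]\Rightarrow\nu$ for probability measures $\mu,\nu$ on $\C$. We ask whether the zeros of $p_n\boxplus_nq_n$ and $p_n\boxtimes_nq_n$ have limit distributions, and what they are.

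\subsection*{Summary of the Results}
Let $\mu,\nu$ be compactly supported, neither a point mass. No symmetry or regularity is required of them.
\begin{enumerate}
\item If the zeros of $p_n,q_n$ satisfy a weak anti-concentration condition, then the two convolutions almost surely have limiting zero distributions $\mu\boxplus\nu$ and $\mu\boxtimes\nu$, see Theorem \ref{thm:main}. In terms of logarithmic potentials,
\[
U_{\mu\boxplus\nu}(z)=\inf_\Gamma\max_{(x,y)\in\Gamma}\big(U_\mu(x)+U_\nu(y)-\log|x+y-z|\big),
\]
where $\Gamma$ runs over homologically non-trivial $2$-cycles. A similar formula holds for $\boxtimes$.
\item For \emph{all} deterministic sequences the formula is an upper bound, and it becomes exact after one suitable zero is deleted from each polynomial, see Theorem \ref{thm:det}.
\item The operations are weakly continuous and agree with free convolution on the real line, see Theorem \ref{thm:description}.
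\item Convolutions of generic polynomial powers converge to these limits, which then live on finitely many curves, see Theorem \ref{thm:powers}.
\item The limits are explicit for rotationally invariant and for elliptic laws, see Theorems \ref{thm:radial} and \ref{thm:elliptic}. For example, a real and an imaginary semicircle law add up to the circular law.
\item Some anti-concentration is necessary, and our condition has the correct scale, see Section \ref{sec:examples}.
\end{enumerate}

\subsection*{Background}
\textsc{(i)} For real zeros, the finite free convolutions converge to Voiculescu's free convolutions \cite{Voi}, see \cite{Mar,AP,AGP,JKM,Fuj}. The proofs use moments, positivity of coefficients or interlacing. For complex zeros the last two are unavailable, and holomorphic moments determine the potential only near infinity. A variational formula for $U_{\mu\boxplus\nu}(z)$, for real measures and real $z$ to the left of the support, is due to Belius, Concetti and Genovese \cite{BCG}.

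\textsc{(ii)} For complex zeros, the results known to us concern the special $q$ corresponding to the heat flow, repeated differentiation and related differential operators. There, $p$ has independent coefficients \cite{COR,HHJK}, comes from a Gaussian matrix \cite{Ass}, or has structured radial zeros \cite{HP}. I.i.d.\ zeros are treated in \cite{Jal,OR}, under rotational invariance or a uniqueness condition that holds before shocks form. The starting point of the present paper is the work of H\"ofert, Jalowy and Kabluchko \cite{HJK} on the heat flow of polynomial powers, which builds on \cite{BHS}. They observe that their polynomials are finite free convolutions with non-real zeros, and that free convolution no longer describes the limit. Their limiting potential is the height at which two sublevel components merge, that is, a minimax over paths. Our formula is a two-dimensional counterpart of it. We are not aware of an earlier limit theorem in which both $\mu$ and $\nu$ are general measures on $\C$.

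\textsc{(iii)} The convolutions are integrals over a $2$-cycle in a complex surface, and deforming the cycle gives the upper bound. The difficulty is the lower bound. The phase need not be smooth or finite, and the integral really can cancel. We multiply the integral by an integral of the \emph{reciprocal} integrand over a dual chain, and show that a sum of such products equals an intersection number up to a boundary term. This identity is modelled on the twisted period relations of Cho and Matsumoto \cite{CM,Mat}, and we prove it with a weighted Bochner--Martinelli kernel in the spirit of \cite{BA}. The dual chain is found by linear algebra and the maximum principle, on a grid adapted to $\mu$ and $\nu$.

\subsection*{Structure of the Paper}
Section \ref{sec:main} contains the precise statements. The two convergence theorems are proved in Section \ref{sec:existence}, and the remaining theorems in Section \ref{sec:description}. Section \ref{sec:examples} gives two examples in which cancellation changes the limit.

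\section{Main Results}\label{sec:main}

In this section $\mu,\nu$ are compactly supported probability measures on $\C$. We write $U_\mu(x)=\int\log|x-a|\,\mu(da)$ and $m_\mu=2\partial_xU_\mu$. A sequence of monic polynomials $p_n$ of degree $n$ \emph{has limit $\mu$} if its zeros are uniformly bounded and $\mu[p_n]\Rightarrow\mu$. The degree may run through any infinite set of positive integers.

The symbol $\boxdot$ stands for either $\boxplus$ or $\boxtimes$. Let $\Sp=\C\cup\{\infty\}$. For $z\in\C$, with $z\ne0$ in the multiplicative case, define
\begin{align*}
\boxplus:&\quad T_z(y)=z-y, & G(z;x,y)&=U_\mu(x)+U_\nu(y)-\log|x+y-z|,\\
\boxtimes:&\quad T_z(y)=z/y, & G(z;x,y)&=U_\mu(x)+U_\nu(y)-\log|1-xy/z|.
\end{align*}
The logarithmic singularities at infinity cancel, so $G(z;\cdot)$ extends to an upper semicontinuous function on
\[
Y_z=\{(x,y)\in\Sp\times\Sp:x\neq T_z(y)\}.
\]
This complex surface is homotopy equivalent to a $2$-sphere. We call a compact $2$-cycle $\Gamma$ in $Y_z$ \emph{essential} if its class in $H_2(Y_z;\Z)\cong\Z$ is non-zero, and set
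\begin{equation}\label{eq:W}
W(z)=\inf_{\Gamma\text{ essential}}\ \max_{(x,y)\in\Gamma}G(z;x,y).
\end{equation}
For $\boxplus$, let $E$ be the set of sums $a+b$ with $\mu(\{a\})+\nu(\{b\})\ge1$. For $\boxtimes$, let $E$ consist of the corresponding products $ab$ and of $0$. If neither measure is a point mass, then $E$ is finite.

Now let $p_n,q_n$ be random, not necessarily independent. List the zeros of $p_n$ and then those of $q_n$ as $\zeta_1,\dots,\zeta_{2n}$, each group in any order, possibly a random one. Put
\[
\mathcal Q_n(r)=\max_{k\le 2n}\ \sup_Z\ \mathbb P(|\zeta_k-Z|\le r),
\]
where $Z$ runs over all measurable functions of $(\zeta_l)_{l\ne k}$. Our anti-concentration condition is
\begin{equation}\label{eq:AC}
\sum_n n^2\,\mathcal Q_n(e^{-\eps n})<\infty\qquad\text{for every }\eps>0.
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that neither $\mu$ nor $\nu$ is a point mass. Then $W$ is finite and continuous on $\C\setminus E$, and there is a unique compactly supported probability measure $\mu\boxdot\nu$ with
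\[
U_{\mu\boxdot\nu}(z)=W(z),\qquad z\in\C\setminus E.
\]
If random polynomials $p_n,q_n$ almost surely have limits $\mu,\nu$ and satisfy \eqref{eq:AC}, then almost surely
\[
\mu[p_n\boxdot_nq_n]\Rightarrow\mu\boxdot\nu.
\]
\end{theorem}

\begin{remark}\label{rem:models}
The hypotheses hold if $p_n$ and $q_n$ are independent and each is of one of the following types.
\begin{enumerate}
\item[(a)] Take any deterministic sequence with a limit. Move its zeros independently and uniformly in disks, or segments, of radius $\sigma_n\to0$, where $\frac1n\log\sigma_n\to0$. Every compactly supported law arises in this way.
\item[(b)] The zeros are i.i.d., with a compactly supported law that gives mass $O(|\log r|^{-4})$ to disks of small radius $r$, uniformly in the center.
\item[(c)] The zeros are the eigenvalues of a normalized complex Ginibre, GUE or Haar unitary matrix, in uniformly random order. Given the others, an eigenvalue has density $|f|^2/\|f\|_2^2$ with respect to the weight of the ensemble, where $\deg f=n-1$. By the reproducing property, its conditional law is therefore dominated by the one-point intensity, which is $O(n)$ times area or length.
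\end{enumerate}
I.i.d.\ zeros whose law has atoms do not satisfy \eqref{eq:AC} unless they are perturbed as in (a).
\end{remark}

Theorem \ref{thm:main} rests on a statement without randomness. Write $p^{[i]}(z)=p(z)/(z-a_i)$.

\begin{theorem}\label{thm:det}
Let $p_n,q_n$ be any deterministic sequences with limits $\mu,\nu$.
\begin{enumerate}
\item Wherever $W(z)$ is defined, $\limsup_n\frac1n\log|(p_n\boxdot_nq_n)(z)|\le W(z)$.
\item If neither $\mu$ nor $\nu$ is a point mass, then for every $z\notin E$,
\[
\lim_{n\to\infty}\frac1n\log\max_{i,j\le n}\big|(p_n^{[i]}\boxdot_{n-1}q_n^{[j]})(z)\big|=W(z).
\]
\end{enumerate}
\end{theorem}

In particular, $\mu\boxdot\nu$ has the largest potential among all possible limits of $\mu[p_n\boxdot_nq_n]$. The next theorem justifies our notation.

\begin{theorem}\label{thm:description}
On compactly supported laws that are not point masses, the following holds.
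\begin{enumerate}
\item The operation $\boxdot$ is commutative. It is weakly continuous on pairs of measures supported in a fixed disk.
\item If $\mu,\nu$ live on $\R$, then $\mu\boxplus\nu$ is their free additive convolution. If moreover $\nu$ lives on $[0,\infty)$, then $\mu\boxtimes\nu$ is their free multiplicative convolution.
\item The measure $\mu\boxdot\nu$ has no atoms outside $E$. If $\mu(\{a\})+\nu(\{b\})>1$, then
$(\mu\boxplus\nu)(\{a+b\})=\mu(\{a\})+\nu(\{b\})-1$.
\end{enumerate}
\end{theorem}

On the real line, the additive part of (3) is due to Bercovici and Voiculescu \cite{BV}.

\begin{remark}
If $U_\mu$ and $U_\nu$ are $C^1$, then $G(z;\cdot)$ is a proper $C^1$ function on $Y_z$, so $W(z)$ is a critical value by the deformation lemma. At finite points the critical point equations read
\[
\boxplus:\ \ m_\mu(x)=m_\nu(y)=\frac1{x+y-z},\qquad\qquad
\boxtimes:\ \ x\,m_\mu(x)=y\,m_\nu(y)=\frac{xy}{xy-z}.
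\]
These are the subordination equations of free probability \cite{Bia}. On the line, analyticity in $z$ selects the relevant solution. In the plane, \eqref{eq:W} selects the relevant critical value.
\end{remark}

For polynomial powers, the setting of \cite{BHS,HJK}, generic zeros can take the place of randomness.

\begin{theorem}\label{thm:powers}
Let $P(z)=\prod_j(z-\lambda_j)^{\alpha_j}$ and $Q(z)=\prod_l(z-\kappa_l)^{\beta_l}$ have degree $\alpha$ and at least two distinct zeros each. Then $\mu[P]\boxdot\mu[Q]$ is supported on finitely many real analytic arcs and points. For fixed multiplicities and Lebesgue almost all $(\lambda,\kappa)$,
\[
\mu[P^n\boxdot_{\alpha n}Q^n]\Rightarrow\mu[P]\boxdot\mu[Q].
\]
\end{theorem}

Finally, we evaluate the minimax for two families. For rotationally invariant $\mu$, let $r_\mu(u)=\inf\{r:\mu(\{|a|\le r\})\ge u\}$. Put $g_\mu(s)=\int_{1-s}^1\log r_\mu(u)\,du$ and $\phi(s)=s\log s$ for $s\in[0,1]$.

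\begin{theorem}\label{thm:radial}
If $\mu,\nu\neq\delta_0$ are rotationally invariant, then for $z\ne0$,
\begin{align*}
U_{\mu\boxplus\nu}(z)&=\sup_{\substack{s,t\ge0\\ s+t\le1}}\big(g_\mu(s)+g_\nu(t)+\phi(1-s)+\phi(1-t)-\phi(1-s-t)+(1-s-t)\log|z|\big),\\
U_{\mu\boxtimes\nu}(z)&=\sup_{0\le s\le1}\big(g_\mu(s)+g_\nu(s)+\phi(s)+\phi(1-s)+(1-s)\log|z|\big).
\end{align*}
\end{theorem}

For $s>0$ and $t\in\C$ with $|t|\le s$, the \emph{elliptic law} $\el_{s,t}$ is the image of the uniform law on $\{|w|\le\sqrt s\}$ under $w\mapsto w+t\bar w/s$. Thus $\el_{1,0}$ is the circular law, and $\semi_t:=\el_{|t|,t}$ is the semicircle law on the segment $[-2\sqrt t,2\sqrt t]$. We set $\semi_0=\delta_0$.

\begin{theorem}\label{thm:elliptic}
We have $\el_{s_1,t_1}\boxplus\el_{s_2,t_2}=\el_{s,t}$, where $t=t_1+t_2$ and $s=\max(s_1,s_2,|t|)$.
\end{theorem}

\begin{remark}\label{rem:new}
Several features have no analogue on the line.
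\begin{enumerate}
\item The circular law is idempotent for $\boxplus$. By Theorem \ref{thm:radial}, its $\boxtimes$-square is uniform on the circle of radius $1/e$.
\item We have $\semi_1\boxplus\semi_{-1}=\el_{1,0}$. So for independent GUE matrices $A,B$, the zeros of $\E_V\det(z-A-iVBV^*)$ fill the unit disk, whereas the eigenvalues of $A+iVBV^*$ fill the disk of radius $\sqrt2$. Thus $\mu\boxplus\nu$ is in general not the Brown measure of the free sum.
\item The operation is not associative: $(\semi_1\boxplus\semi_1)\boxplus\semi_{-1}=\el_{2,1}$, but $\semi_1\boxplus(\semi_1\boxplus\semi_{-1})=\semi_1$. Since $\boxplus_n$ is associative, condition \eqref{eq:AC} is not inherited by convolutions.
\end{enumerate}
\end{remark}

\begin{remark}
The heat flow is the convolution $e^{-\frac t{2n}\partial_z^2}p=p\boxplus_nH_n^t$, where
\begin{equation}\label{eq:Hermite}
H_k^t(z)=e^{-\frac t{2n}\partial_z^2}z^k
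\end{equation}
is a rescaled Hermite polynomial and $H_n^t$ has limit $\semi_t$. By Theorem \ref{thm:det}, every heat flow limit $\mu_t$ started from a law $\mu_0$ that is not a point mass satisfies $U_{\mu_t}\le U_{\mu_0\boxplus\semi_t}$ for $t\neq 0$. This includes the measures of \cite{HJK}. Equality holds for the Weyl polynomials of \cite{HHJK} by Theorem \ref{thm:elliptic}, but not in general, see Section \ref{sec:examples}.
\end{remark}

\section{Existence of a limiting distribution}\label{sec:existence}

\subsection{The apolar form and the upper bound}
We treat both convolutions at once by working on the sphere. Let $\jp x=\sqrt{1+|x|^2}$, and let $\chi(x,y)=|x-y|/(\jp x\jp y)$ be the chordal metric, for which $\Sp$ has diameter $1$. Until the end of Section \ref{sec:lower}, disks and distances refer to $\chi$, and $\mu,\nu$ are arbitrary probability measures on $\Sp$.

The surface $Y=\{(x,y)\in\Sp\times\Sp:x\ne y\}$ deformation retracts onto the sphere $\Gamma_0=\{\chi=1\}=\{(x,-1/\bar x)\}$. Define
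\[
u_\mu(x)=\int\log\chi(x,a)\,\mu(da),\qquad \Phi(x,y)=u_\mu(x)+u_\nu(y)-\log\chi(x,y),
\]
and let $c(\mu,\nu)=\inf_\Gamma\max_\Gamma\Phi$, the infimum being over essential cycles in $Y$.

For $a,b\in\C^n$, the \emph{apolar form} and its normalized size are
\[
\{a,b\}=\frac1{n!}\sum_{\sigma\in S_n}\prod_i(a_i-b_{\sigma(i)}),\qquad
\cP(a,b)=\frac{|\{a,b\}|}{N},\qquad N=\prod_i\jp{a_i}\jp{b_i}.
\]
If points of $\Sp$ are represented by unit vectors of $\C^2$, then $n!\,\cP$ is the modulus of the permanent of $(\det(a_i,b_j))_{i,j}$. Hence $\cP$ extends to $\Sp^n\times\Sp^n$ and is invariant under rotations of $\Sp$. Let $a^{[i]}$ be $a$ with the $i$-th entry deleted, and put $\cP^*(a,b)=\max_{i,j}\cP(a^{[i]},b^{[j]})$. Expanding the permanent along a row shows that $\cP\le\cP^*$.

\begin{prop}\label{prop:sphere}
Let $a=a^{(n)}$ and $b=b^{(n)}$ in $\Sp^n$ have empirical measures $\mu_n\Rightarrow\mu$ and $\nu_n\Rightarrow\nu$. Then $\limsup_n\frac1n\log\cP^*(a,b)\le c(\mu,\nu)$. If
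\begin{equation}\label{eq:ND}
\mu(\{x\})+\nu(\{x\})<1\qquad\text{for all }x\in\Sp,
\end{equation}
then $c(\mu,\nu)$ is finite and $\frac1n\log\cP^*(a,b)\to c(\mu,\nu)$.
\end{prop}

After a rotation we may assume that none of the countably many points $a^{(n)}_i,b^{(n)}_j$ is $\infty$. Let $p,q$ be the monic polynomials with zeros $a,b$, and let $\Phi_n$ be the function $\Phi$ for $\mu_n,\nu_n$. The function $p(x)q(y)/(x-y)^n$ is holomorphic on $Y$ and has modulus $Ne^{n\Phi_n}$. The form $\omega=dx\wedge dy/(x-y)^2$ is holomorphic on $Y$ as well.

\begin{lemma}\label{lem:int}
We have $\int_{\Gamma_0}\omega=-2\pi i$. For every piecewise smooth $2$-cycle $\Gamma$ in $Y$,
\[
\int_\Gamma\frac{p(x)q(y)}{(x-y)^n}\,\omega=\frac{\{a,b\}}{n+1}\int_\Gamma\omega.
\]
\end{lemma}
\begin{proof}
Both forms are closed, so it suffices to take $\Gamma=\Gamma_0$. There $\omega=dx\wedge d\bar x/(1+|x|^2)^2$ and
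\[
\frac{p(x)q(y)}{(x-y)^n}=(1+|x|^2)^{-n}\prod_i(a_i-x)(1+b_i\bar x).
\]
Let $e_k$ denote the elementary symmetric polynomials. Only the terms $(-1)^ke_{n-k}(a)e_k(b)|x|^{2k}$ of the product survive the angular integration. The claim follows from
\[
\frac1\pi\int_\C\frac{|x|^{2k}\,d^2x}{(1+|x|^2)^{n+2}}=\frac1{(n+1)\binom nk},\qquad
\{a,b\}=\sum_k\frac{(-1)^ke_{n-k}(a)e_k(b)}{\binom nk}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition \ref{prop:sphere}]
The sets $\{\Phi<h\}$ are open, so smooth cycles suffice in the definition of $c(\mu,\nu)$. For a smooth essential cycle $\Gamma$, Lemma \ref{lem:int} gives $\cP(a,b)\le C_\Gamma(n+1)\exp(n\max_\Gamma\Phi_n)$.

Define $\Phi^\delta$ and $\Phi_n^\delta$ by using the kernel $\log\max(\chi,\delta)$ in the two potentials. Then $\Phi_n\le\Phi_n^\delta\to\Phi^\delta$ uniformly as $n\to\infty$. By compactness, $\max_\Gamma\Phi^\delta\downarrow\max_\Gamma\Phi$ as $\delta\downarrow0$. Hence $\limsup\frac1n\log\cP(a,b)\le c(\mu,\nu)$. Now apply this to the maximizing pairs $(a^{[i]},b^{[j]})$, whose empirical measures also converge to $\mu,\nu$.
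\end{proof}

\subsection{A period relation}
Fix $a,b\in\C^n$. Put $M_{ij}=\{a^{[i]},b^{[j]}\}$ and
\[
F(x,y)=\frac{p(x)q(y)}{(x-y)^{n+1}},\qquad Y'=\{(x,y)\in\C^2:(x-y)p(x)q(y)\ne0\}.
\]
On $Y'$ we consider the holomorphic form
\begin{equation}\label{eq:Omega}
\Omega=\frac{(x-y)^n}{p(x)q(y)}\cdot\frac1n\sum_{i,j}\frac{(a_i-b_j)M_{ij}}{(x-a_i)(y-b_j)}\,dx\wedge dy.
\end{equation}

On $Y\times Y'$ we use coordinates $(x,y;x',y')$. Set $w=(w_1,w_2)=(x-x',y-y')$ and
\begin{gather*}
K=\frac{F(x,y)}{F(x',y')},\qquad s_k=\frac{\bar w_k}{|w|^2},\qquad \psi=s_1\,ds_2-s_2\,ds_1=\frac{\bar w_1\,d\bar w_2-\bar w_2\,d\bar w_1}{|w|^4},\\
A=\sum_i\frac1{(x-a_i)(x'-a_i)},\qquad B=\sum_j\frac1{(y-b_j)(y'-b_j)},\qquad D=\frac{n+1}{(x-y)(x'-y')},\\
\beta_1=A\,dx'-D\,(dx'-dy'),\qquad\beta_2=B\,dy'+D\,(dx'-dy').
\end{gather*}
Our kernel is the $3$-form
\begin{equation}\label{eq:Theta}
\Theta=K\,dw_1\wedge dw_2\wedge(\psi+s_1\beta_2-s_2\beta_1).
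\end{equation}

It is smooth on $(Y\times Y')\setminus\{w=0\}$. Indeed, write $F=\frac{pq}{(x-y)^n}\cdot\frac1{x-y}$. The first factor is holomorphic on $Y$, and remains so after multiplication by $A$, $B$ or $D$. It remains to see that the forms
\begin{equation}\label{eq:fixed}
\frac{dw_1\wedge dw_2\wedge\psi}{x-y},\qquad\frac{s_k\,dw_1\wedge dw_2}{x-y},
\end{equation}
which do not depend on $n,a,b$, are smooth at $x=\infty$ and at $y=\infty$. Near $x=\infty$ use the coordinate $\zeta=1/w_1$. Then $dw_1=-\zeta^{-2}d\zeta$, while each of
\[
\frac1{x-y}=\frac{\zeta}{1+\zeta(x'-y)},\qquad s_1=\frac{\zeta}{1+|\zeta w_2|^2},\qquad s_2=\bar\zeta\bar w_2s_1,\qquad \psi=s_1^2\,d(\bar\zeta\bar w_2)
\]
is $\zeta$ times a smooth function or form. The case $y=\infty$ is symmetric.

\begin{lemma}\label{lem:period}
Let $\Gamma$ be a $2$-cycle in $Y$ and $\Sigma$ a $2$-chain in $Y'$, both compact and piecewise smooth, with real coefficients. Suppose that they meet only transversally, at finitely many smooth interior points, and let $\Gamma\cdot\Sigma$ be their intersection number. Then
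\[
\int_\Gamma\omega\cdot\int_\Sigma\Omega+\int_{\Gamma\times\partial\Sigma}\Theta=4\pi^2\,\Gamma\cdot\Sigma.
\]
\end{lemma}
\begin{proof}
We first compute $d\Theta$. Write $\equiv$ for equality modulo $dw_1$ and $dw_2$, so that $dx\equiv dx'$ and $dy\equiv dy'$. Put $\beta=w_1\beta_1+w_2\beta_2$. Logarithmic differentiation of $K$ gives $dK\equiv-K\beta$. Also $d\beta_1\equiv d\beta_2\equiv0$, because $dA$, $dB$, $dD$ are congruent to multiples of $dx'$, $dy'$, $dx'-dy'$, respectively.

From $s_1w_1+s_2w_2=1$ we obtain $ds_1\equiv-w_2\psi$ and $ds_2\equiv w_1\psi$. Therefore
\[
d\psi\equiv0,\qquad d(s_1\beta_2-s_2\beta_1)\equiv\beta\wedge\psi,\qquad\beta\wedge(s_1\beta_2-s_2\beta_1)=\beta_1\wedge\beta_2.
\]
The two terms of $d\Theta$ containing $\beta\wedge\psi$ cancel, and we are left with
\[
d\Theta=-K\,dw_1\wedge dw_2\wedge\beta_1\wedge\beta_2=-K\,(AB-DA-DB)\,dx\wedge dy\wedge dx'\wedge dy'.
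\]

Next we integrate over $\Gamma$. Apply Lemma \ref{lem:int} in degree $n-1$, and differentiate it in degree $n$ using $\partial_{a_i}\{a,b\}=\frac1n\sum_jM_{ij}$ and $\partial_{b_j}\{a,b\}=-\frac1n\sum_iM_{ij}$. With $I=\frac1n\int_\Gamma\omega$, this yields
\begin{gather*}
\int_\Gamma\frac{F\,dx\wedge dy}{(x-a_i)(y-b_j)}=IM_{ij},\\
\int_\Gamma\frac{(n+1)F\,dx\wedge dy}{(x-a_i)(x-y)}=-I\sum_jM_{ij},\qquad
\int_\Gamma\frac{(n+1)F\,dx\wedge dy}{(y-b_j)(x-y)}=I\sum_iM_{ij}.
\end{gather*}
Since
\[
\frac1{(x'-a_i)(y'-b_j)}+\frac1{x'-y'}\Big(\frac1{x'-a_i}-\frac1{y'-b_j}\Big)=\frac{a_i-b_j}{(x'-y')(x'-a_i)(y'-b_j)},
\]
we conclude that $\int_{\Gamma\times\Sigma}d\Theta=-\int_\Gamma\omega\cdot\int_\Sigma\Omega$.

Finally, apply Stokes' theorem to $(\Gamma\times\Sigma)\setminus\{|w|<\delta\}$. By transversality, $w$ is a local coordinate on $\Gamma\times\Sigma$ near each intersection point, and its orientation is the sign of the intersection. There $\Theta=dw_1\wedge dw_2\wedge\psi+O(|w|^{-2})$. The Bochner--Martinelli form $dw_1\wedge dw_2\wedge\psi$ has integral $4\pi^2$ over every sphere $|w|=\delta$. Letting $\delta\to0$ proves the lemma.
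\end{proof}

\subsection{Choice of a grid}
The chain $\Sigma$ has to stay away from the zeros, which may become dense, and it should not depend on $n$. We will build it from products of edges of two graphs.

\begin{lemma}\label{lem:grid}
Let $\eps\in(0,1)$, $L=e^{5/\eps}$ and $\eta\in(0,1/2)$. Let $\mu_n\Rightarrow\mu$ be empirical measures of $n$ points. After passing to a subsequence, there are a finite connected graph $\cG\subset\C$ made of circular arcs and real numbers $\ell(e)$, one for each edge $e$, with the following properties.
\begin{enumerate}
\item Every face of $\cG$ in $\Sp$ has diameter at most $2\eta$.
\item We have $u_\mu\le\ell(e)+\eps$ on the closed faces adjacent to $e$.
\item We have $\liminf_n\inf_eu_{\mu_n}\ge\ell(e)$. For large $n$, the support of $\mu_n$ has distance at least $n^{-3}$ from $\cG$.
\item For every $x\in e$, we have $\ell(e)\ge\int\log\max(\chi(x,a),\eta/L)\,\mu(da)-\eps$.
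\end{enumerate}
\end{lemma}
\begin{proof}
Choose finitely many centers such that the open disks of radius $\eta/L$ around them cover $\Sp$. For a center $o$ put
\[
\ell^\pm(\rho)=\int\log|\rho\pm\chi(o,a)|\,\mu(da),
\]
and define $\ell_n^-$ in the same way from $\mu_n$. By the triangle inequality, $u_\mu\le\ell^+(\rho)$ on the closed disk of radius $\rho$ around $o$, and $u_{\mu_n}\ge\ell_n^-(\rho)$ on its boundary.

For every $d>0$,
\[
\int_0^\infty\log\frac{\rho+d}{|\rho-d|}\,\frac{d\rho}\rho=\frac{\pi^2}2<5=\eps\log L.
\]
Hence $\ell^+(\rho)\le\ell^-(\rho)+\eps$ on a subset of $[\eta/L,\eta]$ of positive measure. The map $a\mapsto\log|\cdot-\chi(o,a)|$ is continuous from $\Sp$ to $L^1[0,1]$. So $\ell_n^-\to\ell^-$ in $L^1$, and almost everywhere along a subsequence. By the Borel--Cantelli lemma, almost every $\rho$ also satisfies $|\rho-\chi(o,a)|\ge n^{-3}$ for all $a$ in the support of $\mu_n$ and all large $n$.

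For one center after another, choose a radius with these three properties. By avoiding finitely many values each time, we ensure that the circles miss $\infty$, meet transversally and have no triple points. Discard every disk contained in another one. Label the remaining open disks $D_1,\dots,D_m$ so that their levels $\ell_k=\ell^-(\rho_k)$ are non-decreasing, and define
\[
\cG=\bigcup_k\Big(\partial D_k\setminus\bigcup_{l>k}D_l\Big).
\]
As vertices take all crossing points of circles that lie on $\cG$, subdividing further if necessary. Put $\ell(e)=\ell_k$ for an edge $e\subset\partial D_k$. Then (3) holds.

The complement of $\cG$ is the disjoint union of the open sets $D_k\setminus\bigcup_{l>k}\overline{D_l}$, which gives (1). Each of these sets has connected complement, since no $D_l$ with $l\neq k$ is contained in $D_k$. Thus all faces are simply connected, and $\cG$ is connected.

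An interior point of an edge $e\subset\partial D_k$ lies outside $\overline{D_l}$ for all $l>k$. So each adjacent face lies in some $D_l$ with $l\le k$. On $\overline{D_l}$ we have $u_\mu\le\ell_l+\eps\le\ell_k+\eps$, which is (2). Finally, (4) follows from $\ell_k\ge\ell^+(\rho_k)-\eps$, because $\rho_k+\chi(o,a)\ge\max(\chi(x,a),\eta/L)$ for $x\in\partial D_k$.
\end{proof}

\subsection{The dual chain and the lower bound}\label{sec:lower}
\begin{proof}[Proof of the lower bound in Proposition \ref{prop:sphere}]
Fix $\eps\in(0,1)$ and an arbitrary subsequence. We will find a real number $h_*$ and a further subsequence along which
\begin{equation}\label{eq:goal}
c(\mu,\nu)\le h_*+2\eps,\qquad\liminf_n\frac1n\log\cP^*(a,b)\ge h_*-\eps.
\end{equation}
Together with the upper bound, this proves the proposition, including the finiteness of $c(\mu,\nu)$.

\emph{Step 1: the cell complex.}
By \eqref{eq:ND} and compactness, there are $\kappa,\delta\in(0,1)$ such that every disk of radius $2\delta$ has $(\mu+\nu)$-mass at most $1-\kappa$. Put $r=8\eta/\eps$, and choose $\eta$ so small that $2r\le\delta$ and
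\begin{equation}\label{eq:eta}
(1-\kappa)\log(\eta/L)+2\log\delta-2\eps-\log(2r)>2.
\end{equation}
This is possible because the left side is $\kappa\log(1/\eta)$ plus a constant. Let $\cG_1,\cG_2$ be the graphs of Lemma \ref{lem:grid} for $\mu_n$ and $\nu_n$. We write $e$ for edges of $\cG_1$ and $f$ for edges of $\cG_2$.

Each graph has a piecewise smooth dual cell decomposition of $\Sp$. It consists of a point $o$ in every face, an arc $e^*$ crossing each edge $e$ once and transversally, and a $2$-cell $v^*$ around every vertex $v$. The set $e\cup e^*$ lies in the closed faces adjacent to $e$, and $v^*$ lies in the closed faces containing $v$. Both therefore have diameter at most $4\eta$. Orient the edges so that all crossings $(e,e^*)$ are positive. If $\partial e=\sum_v[v:e]\,v$, then $\partial v^*=\pm\sum_e[v:e]\,e^*$.

Give $\Sp\times\Sp$ the product of the two dual decompositions. Call a cell \emph{admissible} if $\chi\ge r$ on its closure. The admissible cells form a subcomplex of $Y$. Its $2$-cells are of three types: $\{o\}\times v^*$, $v^*\times\{o\}$, and the \emph{rectangles} $e^*\times f^*$. The \emph{height} of an admissible rectangle is
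\[
h(e,f)=\ell(e)+\ell(f)-\log\min_{e^*\times f^*}\chi.
\]
On $(e\cup e^*)\times(f\cup f^*)$ the function $\chi$ varies by at most $8\eta=\eps r$. Hence $e\times f\subset Y$, and Lemma \ref{lem:grid} (2) and (3) give
\begin{equation}\label{eq:heights}
\max_{e^*\times f^*}\Phi\le h(e,f)+2\eps,\qquad\liminf_n\inf_{e\times f}\Phi_n\ge h(e,f)-\eps.
\end{equation}

The closed cells meeting $\Gamma_0$ form a subcomplex on which $\chi\ge1-8\eta\ge\frac12\ge r$. It carries a cellular cycle $\Gamma_1$ homologous to $\Gamma_0$ in $Y$. Consider all cycles $\Gamma_1+\partial T$, where $T$ is a rational combination of admissible $3$-cells. Each of them contains a rectangle, because $\omega$ has integral $-2\pi i$ over the cycle and vanishes on the other two types of cells. Let $h_*$ be the minimum, over these cycles, of the largest height of a rectangle in the cycle. It is attained since there are only finitely many heights.

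\emph{Step 2: a low cycle.}
Let $\Gamma$ attain $h_*$. By \eqref{eq:heights}, $\Phi\le h_*+2\eps$ on its rectangles. Fix a dual vertex $o$, and let $\{o\}\times S$ be the part of $\Gamma$ lying in $\{o\}\times\Sp$. Since $\partial\Gamma=0$, every $1$-cell of $\{o\}\times\partial S$ is a side of a rectangle of $\Gamma$.

The support of $S$ is a compact subset of $\Sp\setminus\{o\}$, and its topological boundary lies in the support of $\partial S$. On $\Sp\setminus\{o\}$ the function
\[
y\mapsto\Phi(o,y)=u_\mu(o)+\int\log\frac{\chi(y,b)}{\chi(y,o)}\,\nu(db)
\]
is subharmonic or identically $-\infty$, as one sees by rotating $o$ to $\infty$. By the maximum principle, $\Phi\le h_*+2\eps$ on $\{o\}\times S$. The same argument applies to the cells $v^*\times\{o\}$. An integer multiple of $\Gamma$ is an essential cycle, so the first inequality in \eqref{eq:goal} follows.

\emph{Step 3: a high dual chain.}
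Let $\mathcal H$ be the set of admissible rectangles of height at least $h_*$. Restricting the coefficients of a $2$-chain to $\mathcal H$ gives a vector in $\mathbb Q^{\mathcal H}$. By the minimality of $h_*$, the vector of $\Gamma_1$ is not in the span of the vectors of the boundaries of admissible $3$-cells. So there is $(\sigma_{ef})\in\mathbb Q^{\mathcal H}$ that is orthogonal to all the latter and has scalar product $1$ with the former. Put $\sigma_{ef}=0$ outside $\mathcal H$, and define
\[
\Sigma=\sum_{e,f}\sigma_{ef}\;e\times f.
\]
This chain does not depend on $n$, and it lies in $Y'$ for large $n$. The cell $e\times f$ meets the dual $2$-skeleton only in one interior point of $e^*\times f^*$. The intersection is transversal and always has the same sign. Thus $\Gamma_1\cdot\Sigma=\pm1$.

The coefficient of $\{v\}\times f$ in $\partial\Sigma$ is $\sum_e[v:e]\sigma_{ef}$. By orthogonality it vanishes whenever $v^*\times f^*$ is admissible. The same holds for the cells $e\times\{v\}$. Hence every point $(x,y)$ of $\partial\Sigma$ satisfies $\chi(x,y)\le r+8\eta\le2r\le\delta$.

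Let such a point lie in $e\times f$. The disks of radius $\delta$ around $x$ and $y$ lie in one disk of radius $2\delta$, so Lemma \ref{lem:grid} (4) gives
\[
\ell(e)+\ell(f)\ge(1-\kappa)\log(\eta/L)+2\log\delta-2\eps.
\]
By \eqref{eq:eta} and Lemma \ref{lem:grid} (3), we conclude that $\Phi_n\ge2$ on $\partial\Sigma$ for large $n$.

\emph{Step 4: application of the period relation.}
We apply Lemma \ref{lem:period} to $\Gamma_1$ and $\Sigma$. The constants $C$ below do not depend on $n$.

On $\Gamma_1$ the functions $pq$, $p^{[i]}q$ and $pq^{[j]}$, divided by $(x-y)^n$, have modulus at most $2^nN$, and $1/(x-y)$ is bounded. On $\partial\Sigma$ we have $|1/F|\le Ce^{-2n}/N$. On all of $\Sigma$, the quantities $|x'-a_i|$ and $|y'-b_j|$ are at least $n^{-3}$, and $1/(x'-y')$ is bounded. The forms \eqref{eq:fixed} are bounded on $\Gamma_1\times\partial\Sigma$. Therefore
\[
\Big|\int_{\Gamma_1\times\partial\Sigma}\Theta\Big|\le Cn^42^ne^{-2n}\to0,
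\]
and Lemma \ref{lem:period} shows that $|\int_\Sigma\Omega|\to2\pi$.

On the other hand, $|(a_i-b_j)M_{ij}|\le N\cP^*(a,b)$, so \eqref{eq:Omega} gives
\[
\Big|\int_\Sigma\Omega\Big|\le Cn^7\,\cP^*(a,b)\exp\big(-n\inf_\Sigma\Phi_n\big).
\]
All rectangles in $\mathcal H$ have height at least $h_*$. The second inequality in \eqref{eq:goal} now follows from \eqref{eq:heights}.
\end{proof}

\begin{corollary}\label{cor:cont}
The function $c$ is weakly continuous at every pair $(\mu,\nu)$ satisfying \eqref{eq:ND}.
\end{corollary}
\begin{proof}
Let $(\mu^k,\nu^k)\to(\mu,\nu)$. By compactness and the portmanteau theorem, $(\mu^k,\nu^k)$ satisfies \eqref{eq:ND} for large $k$. By Proposition \ref{prop:sphere}, we can choose configurations of increasing sizes $n_k$ whose empirical measures are within L\'evy--Prokhorov distance $1/k$ of $\mu^k,\nu^k$, and for which $|n_k^{-1}\log\cP^*-c(\mu^k,\nu^k)|\le1/k$. Applying the proposition to this sequence gives $c(\mu^k,\nu^k)\to c(\mu,\nu)$.
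\end{proof}

\subsection{Limit of the empirical zero distribution}
We return to compactly supported measures on $\C$.

\begin{proof}[Proof of Theorem \ref{thm:det}]
Represent $a\in\C$ by the vector $(a,1)$. Represent $T_z(b)$ by $(z-b,1)$ for $\boxplus$ and by $(z,b)$ for $\boxtimes$, and let $\varpi_z(b)>0$ be the length of this vector. The determinant of the two vectors is $a+b-z$ or $ab-z$, respectively. So \eqref{eq:def} gives
\[
|(p\boxdot_nq)(z)|=\cP(a,T_zb)\prod_i\jp{a_i}\,\varpi_z(b_i),
\]
and the same holds in degree $n-1$.

Put $\gamma(z)=\int\log\jp a\,\mu(da)+\int\log\varpi_z\,d\nu$, and form $\Phi$ with the pair $(\mu,(T_z)_\#\nu)$. Direct substitution shows that $G(z;x,y)=\Phi(x,T_zy)+\gamma(z)$. Since $(x,y)\mapsto(x,T_zy)$ maps $Y_z$ homeomorphically onto $Y$,
\begin{equation}\label{eq:Wc}
W(z)=c\big(\mu,(T_z)_\#\nu\big)+\gamma(z).
\end{equation}
If neither measure is a point mass and $z\notin E$, then this pair satisfies \eqref{eq:ND}. Both claims now follow from Proposition \ref{prop:sphere}.
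\end{proof}

To pass from the convolutions with deleted zeros to the convolution itself, we use a version of Cayley's classical identity. Fix $z$, non-zero in the multiplicative case. Regard $R=(p\boxdot_nq)(z)$ as a function of the $2n$ zeros. It is affine in each of them.

\begin{lemma}\label{lem:Cayley}
If all zeros have modulus at most $\rho$, then, with $C$ depending only on $z$ and $\rho$,
\[
\big|(p^{[i]}\boxdot_{n-1}q^{[j]})(z)\big|\le C\big(|R|+|\partial_{a_i}R|+|\partial_{b_j}R|+|\partial_{a_i}\partial_{b_j}R|\big).
\]
\end{lemma}
\begin{proof}
Write the kernel $z-a-b$ or $z-ab$ as $\hat a^{\mathsf T}J\hat b$, where $\hat a=(1,a)^{\mathsf T}$ and $J$ is an invertible $2\times2$ matrix depending only on $z$. Let $\sigma$ be a uniform matching of the indices $l\ne i$ with the indices different from $j$. A uniform matching of all indices arises from $\sigma$ by one of $n$ equally likely moves. Either match $i$ with $j$, or choose $l\neq i$ and match $i$ with $\sigma(l)$ and $l$ with $j$.

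With $k_l=\hat a_l^{\mathsf T}J\hat b_{\sigma(l)}$, we thus have $R=\hat a_i^{\mathsf T}X\hat b_j$, where
\[
X=\frac1n\,\E_\sigma\Big[J\prod_{l\ne i}k_l+\sum_{l\ne i}J\hat b_{\sigma(l)}\hat a_l^{\mathsf T}J\prod_{m\ne i,l}k_m\Big]
\]
does not depend on $a_i,b_j$. Hence $\operatorname{tr}(J^{-1}X)=\frac{n+1}n(p^{[i]}\boxdot_{n-1}q^{[j]})(z)$. The entries of $X$ are the four coefficients of $R$ as a polynomial in $a_i,b_j$, and these are bounded by the right side of the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:Wc}, Proposition \ref{prop:sphere} and Corollary \ref{cor:cont}, $W$ is finite and continuous on $\C\setminus E$. Take $p_n,q_n$ as in the theorem. Such sequences exist by Remark \ref{rem:models}(a).

Fix $z\notin E$ and $\eps>0$. If a polynomial $\varphi$ in the zeros is affine in $\zeta_k$, then $\varphi=(\zeta_k-Z)\partial_{\zeta_k}\varphi$ wherever $\partial_{\zeta_k}\varphi\ne0$, with $Z$ a function of the other zeros. Hence
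\[
\mathbb P\big(|\partial_{\zeta_k}\varphi|>e^{\eps n}|\varphi|\big)\le\mathcal Q_n(e^{-\eps n}).
\]
Apply this to $\varphi=R$ and $\varphi=\partial_{a_i}R$. By \eqref{eq:AC} and the Borel--Cantelli lemma, almost surely for large $n$, all derivatives in Lemma \ref{lem:Cayley} have modulus at most $e^{2\eps n}|R|$, simultaneously for all $i,j$. Since $\eps$ is arbitrary, Theorem \ref{thm:det} gives
\begin{equation}\label{eq:pointwise}
\frac1n\log|(p_n\boxdot_nq_n)(z)|\to W(z)
\end{equation}
almost surely. By Fubini's theorem, almost surely \eqref{eq:pointwise} holds for almost every $z$.

If the zeros of $p$ and $q$ have modulus at most $\rho$, then those of $p\boxplus_nq$ and $p\boxtimes_nq$ have modulus at most $2\rho$ and $\rho^2$, respectively. This is due to Walsh and Szeg\H{o}, see \cite[Sections 3.4 and 5.3]{RS}. So the measures $\mu[p_n\boxdot_nq_n]$ are supported in a fixed disk. Along a subsequence converging weakly to some $\theta$, their potentials converge to $U_\theta$ in $L^1_{\mathrm{loc}}$. Hence $U_\theta=W$ almost everywhere. This determines $\theta=\frac1{2\pi}\Delta W$, so the whole sequence converges. A subharmonic function is the limit of its averages over shrinking disks, so $U_\theta=W$ everywhere on $\C\setminus E$.
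\end{proof}

\section{Description of the limiting distribution}\label{sec:description}

\subsection{Proof of Theorem \ref{thm:description}}
(1) Formula \eqref{eq:W} is symmetric in $\mu$ and $\nu$. If $(\mu^k,\nu^k)\to(\mu,\nu)$ within a fixed disk, then the corresponding functions $W$ converge pointwise off $E$, by \eqref{eq:Wc} and Corollary \ref{cor:cont}. Weak convergence follows as at the end of the previous proof.

(2) Take real-rooted sequences with limits $\mu,\nu$, where the zeros of $q_n$ are non-negative in the multiplicative case. Add independent uniform variables on $[0,1/n]$ to all zeros. Then Theorem \ref{thm:main} applies. For such real-rooted sequences the limit is known to be the free convolution, by \cite{AP} for $\boxplus$ and by \cite[Theorem 1.4]{AGP} for $\boxtimes$.

(3) The potential is finite off $E$, so there are no atoms there. Let $\alpha=\mu(\{a\})$ and $\beta=\nu(\{b\})$ satisfy $\alpha+\beta>1$. Put $z=a+b+\xi$ with $\xi\ne0$. Let $\tilde\mu,\tilde\nu$ be the images of $\mu,\nu$ under $x\mapsto(x-a)/\xi$ and $y\mapsto(z-y-a)/\xi$. The same change of variables in $G$ gives
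\[
W(z)=\log|\xi|+c(\tilde\mu,\tilde\nu)+\int\log\jp x\,(\tilde\mu+\tilde\nu)(dx).
\]
As $\xi\to0$, we have $\tilde\mu\Rightarrow\alpha\delta_0+(1-\alpha)\delta_\infty$ and $\tilde\nu\Rightarrow\beta\delta_1+(1-\beta)\delta_\infty$. This pair satisfies \eqref{eq:ND}, so $c(\tilde\mu,\tilde\nu)$ stays bounded. By dominated convergence, the integral is $(2-\alpha-\beta+o(1))\log(1/|\xi|)$. Hence $W(a+b+\xi)/\log|\xi|\to\alpha+\beta-1$. Averaging over circles and using Jensen's formula identifies this limit as the mass at $a+b$.\qed

\subsection{Proof of Theorem \ref{thm:powers}}
The value $R=(P^n\boxdot_{\alpha n}Q^n)(z)$ is a polynomial of degree at most $d=\alpha n$ in each $\lambda_j$ and $\kappa_l$. By symmetry, $\partial_{\lambda_j}$ acts as $n\alpha_j\partial_{a_i}$, where $a_i$ is any copy of $\lambda_j$, and likewise for $\kappa_l$.

For a polynomial $\varphi$ in one variable of degree at most $d$, the set $\{|\varphi'|>d^3|\varphi|\}$ lies within distance $d^{-2}$ of the zeros of $\varphi$, or is empty. Its area is therefore at most $\pi d^{-3}$. Apply the Borel--Cantelli lemma on bounded sets of parameters, and Fubini's theorem. For almost all $(\lambda,\kappa)$ and almost all $z$, the derivatives in Lemma \ref{lem:Cayley} are then eventually at most $d^6|R|$. This gives \eqref{eq:pointwise}, and weak convergence follows as before.

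We turn to the support. We have $G=\frac1\alpha\log|F_z|$, where $F_z$ is the regular function $P(x)Q(y)/(x+y-z)^\alpha$ or $P(x)Q(y)/(1-xy/z)^\alpha$ on $Y_z$. A morphism of complex algebraic varieties is a locally trivial topological fibration over a dense Zariski open subset of its target \cite[Corollaire 5.1]{Ver}. So there is a square-free polynomial $\mathcal D\ne0$ such that $(z,x,y)\mapsto(z,F_z(x,y))$ is a fibration over $\{(z,v):\mathcal D(z,v)\ne0\}$.

Let $z\notin E$. Suppose that $\mathcal D(z,\cdot)$ has no zero on the circle $|v|=e^{\alpha W(z)}$. Then $F_z$ is a fibration over an annulus around this circle. Lifting a radial contraction of the annulus pushes a nearly optimal cycle strictly below the level $W(z)$, which is impossible. Hence $W(z)=\frac1\alpha\log|v|$ for some non-zero root $v$ of $\mathcal D(z,\cdot)$.

Outside a finite set, the non-zero roots are locally holomorphic in $z$. By analytic continuation, the number of their distinct moduli takes its maximal value outside a semialgebraic set with empty interior. Such a set is a finite union of real analytic arcs and points. Off this set, the continuous function $W$ locally agrees with one of the harmonic functions $\frac1\alpha\log|v(z)|$, so $\Delta W=0$ there.\qed

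\subsection{Proof of Theorem \ref{thm:radial}}
Write $p=\sum_k(-1)^ke_k(p)z^{n-k}$. Expanding \eqref{eq:def} gives
\begin{equation}\label{eq:coef}
\begin{aligned}
p\boxplus_nq&=\sum_{k+l\le n}(-1)^{k+l}\frac{(n-k)!\,(n-l)!}{n!\,(n-k-l)!}\,e_k(p)e_l(q)\,z^{n-k-l},\\
p\boxtimes_nq&=\sum_{k\le n}(-1)^k\binom nk^{-1}e_k(p)e_k(q)\,z^{n-k}.
\end{aligned}
\end{equation}
Fix $z\ne0$, and note that $E\subset\{0\}$. By Theorem \ref{thm:main} and its proof, there are deterministic sequences with limits $\mu,\nu$ for which \eqref{eq:pointwise} holds at $z$. If $k/n\to s$, then Cauchy's estimate yields
\[
\limsup\frac1n\log|e_k(p_n)|\le\inf_{r>0}\big(U_\mu(r)-(1-s)\log r\big)=g_\mu(s).
\]
The last equality follows from $U_\mu(r)=\int_0^1\log\max(r,r_\mu(u))\,du$. Pass to a subsequence along which the indices of the largest term in \eqref{eq:coef}, divided by $n$, converge. Stirling's formula then shows that $W(z)$ is at most the stated supremum.

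For the converse we place equally spaced zeros on circles, as in \cite{HP}. Take $n=m^2$ and $p_n=\prod_{j=1}^m(z^m-r_\mu(j/m)^m)$, and define $q_n$ likewise. For $k=m\lfloor sm\rfloor$ we have $|e_k(p_n)|\ge e^{ng_\mu(k/n)}$, and $g_\mu(k/n)\to g_\mu(s)$.

Now rotate the zeros of $p_n$ and of $q_n$ by two angles. Each term of \eqref{eq:coef} is a Fourier coefficient with respect to these angles. So for a suitable choice of them, the sum has modulus at least that of any prescribed term. The rotated sequences still have limits $\mu,\nu$, and Theorem \ref{thm:det} (1) gives the reverse inequality.\qed

\subsection{Proof of Theorem \ref{thm:elliptic}}
Put $w_k^s=\sqrt{n!/k!}\,(s/n)^{(n-k)/2}$. We use two facts from \cite[Theorems 2.1 and 2.6]{HHJK}, rescaled to general $s>0$. For $t=0$ they go back to \cite{KZ}. Let $v_n=\sum_k\xi_kw_k^sz^k$ be the Weyl polynomial with i.i.d.\ uniform signs $\xi_k$. First, for every $t\in\C$, the zero distribution of $e^{-\frac t{2n}\partial_z^2}v_n$ converges in probability to $\el_{\max(s,|t|),t}$. Second, the potential of this law is
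\begin{equation}\label{eq:HHJK}
\max_{0\le\alpha\le1}\Big(\frac{(1-\alpha)(\log s-1)-\alpha\log\alpha}2+\alpha\,U_{\semi_{\alpha t}}(z)\Big).
\end{equation}

By commutativity and continuity we may assume $s_1\ge s_2$ and $|t_j|<s_j$. Extend $\boxplus_n$ bilinearly to polynomials of degree at most $n$, using \eqref{eq:coef}. It commutes with $\partial_z$ in each argument. So the polynomials \eqref{eq:Hermite} satisfy
\begin{equation}\label{eq:HH}
H^{t_1}_{n-k}\boxplus_nH^{t_2}_{n-l}=b_{kl}\,H^t_{n-k-l},\qquad b_{kl}=\frac{(n-k)!\,(n-l)!}{n!\,(n-k-l)!}\le1,
\end{equation}
for $k+l\le n$, and the convolution vanishes for $k+l>n$.

\emph{Lower bound.} Take the Weyl polynomials $v_n$ with parameter $s_1$, normalized to be monic. Their zeros are bounded because $w^{s_1}_{n-k}\le s_1^{k/2}$. For a suitable realization and subsequence, $p_n=e^{-\frac{t_1}{2n}\partial_z^2}v_n$ has limit $\el_{s_1,t_1}$, and $p_n\boxplus_nH_n^{t_2}=e^{-\frac t{2n}\partial_z^2}v_n$ has limit $\el_{s,t}$.

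Taking $\alpha=1$ in \eqref{eq:HHJK} shows that $U_{\semi_{t_2}}\le U_{\el_{s_2,t_2}}$. Formula \eqref{eq:W} is monotone in $U_\nu$. Hence Theorem \ref{thm:det} (1) gives $U_{\el_{s,t}}\le W$ almost everywhere.

\emph{Upper bound.} Fix $z$, and take sequences $p_n,q_n$ with the two given limits for which \eqref{eq:pointwise} holds at $z$. Expand $p_n=\sum_kc_kw_k^{s_1}H_k^{t_1}$. Let $Z$ be Gaussian with density proportional to $e^{-nV}$, where
\[
V(x)=\frac{s_1|x|^2-\operatorname{Re}(\bar t_1x^2)}{s_1^2-|t_1|^2}.
\]
The variables $H_k^{t_1}(Z)$ are the Wick powers of $Z$. They are orthogonal with $\E|H_k^{t_1}(Z)|^2=k!\,(s_1/n)^k$, see also \cite{VEM}. Hence
\[
\E|p_n(Z)|^2=n!\,(s_1/n)^n\sum_k|c_k|^2.
\]

The elliptic law is the equilibrium measure for $V$, so $2U_{\el_{s_1,t_1}}-V$ is at most its value $\log s_1-1$ at the origin. Since this potential is continuous, $\frac1n\log|p_n|\le U_{\el_{s_1,t_1}}+o(1)$ uniformly on $\C$. Thus $\E|p_n(Z)|^2\le(s_1/e)^ne^{o(n)}$, and $\max_k|c_k|\le e^{o(n)}$. The same holds for $q_n$.

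A direct computation gives $w^{s_1}_{n-k}w^{s_2}_{n-l}b_{kl}\le\sqrt{b_{kl}}\,w^{s_1}_{n-k-l}$. By \eqref{eq:HH},
\[
|(p_n\boxplus_nq_n)(z)|\le e^{o(n)}\max_{k\le n}w_k^{s_1}|H_k^t(z)|.
\]
If $k/n\to\alpha$, then $\frac1n\log w_k^{s_1}$ converges to the first term in \eqref{eq:HHJK} with parameter $s_1$. The zeros of $H_k^t$ are bounded and, for $\alpha>0$, asymptotically distributed according to $\semi_{\alpha t}$. So $\limsup\frac1n\log|H_k^t(z)|$ is at most the second term. It follows that $W(z)\le U_{\el_{s,t}}(z)$.\qed

\section{Two simple examples}\label{sec:examples}

\subsection*{Exponentially small noise does not suffice}
Let $p_n=H_n^1$ and $q_n=H_n^{-1}$. Then $p_n\boxplus_nq_n=z^n$ has limit $\delta_0$, whereas $\semi_1\boxplus\semi_{-1}$ is the circular law.

Fix any $\kappa>0$, and let $\tilde p_n,\tilde q_n$ arise by moving each zero by at most $e^{-\kappa n}$. Move the zeros one at a time. The derivative of the convolution with respect to one zero is, up to sign, an average of convolutions with deleted zeros. Theorem \ref{thm:det} (2), applied to the intermediate configurations, therefore gives
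\[
|(\tilde p_n\boxplus_n\tilde q_n)(z)-z^n|\le e^{n(W(z)-\kappa+o(1))}.
\]
In the open unit disk, $\log|z|<W(z)=(|z|^2-1)/2$. So every limiting potential is strictly smaller than $W$ almost everywhere in this disk, and no subsequence of the zero distributions converges to the circular law. Thus the threshold $e^{-o(n)}$ in Remark \ref{rem:models}(a) is optimal.

\subsection*{Smooth limit distributions do not suffice}
Let $\mu=\nu$ have a smooth rotationally invariant density, with mass $\frac12$ in each of the annuli $1<|z|<2$ and $10<|z|<11$. For $n=m(m+1)$ take
\[
p_n=\prod_{j=1}^{m+1}\Big(z^m-r_\mu\big(\tfrac j{m+1}\big)^m\Big),\qquad q_n=\prod_{j=1}^m\Big(z^{m+1}-r_\mu\big(\tfrac jm\big)^{m+1}\Big).
\]
Since $m$ and $m+1$ are coprime, \eqref{eq:coef} gives $p_n\boxtimes_nq_n=z^n\pm p_n(0)q_n(0)$. The limit is uniform on the circle $\log|z|=2g_\mu(1)$, and its potential on this circle is $2g_\mu(1)$. On the same circle, Theorem \ref{thm:radial} with $s=\frac12$ gives
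\[
U_{\mu\boxtimes\mu}(z)-2g_\mu(1)\ge2g_\mu(\tfrac12)-g_\mu(1)-\log2\ge\tfrac12\log5-\log2>0.
\]
So, for $\boxtimes$, smoothness of $\mu$ and $\nu$ cannot replace condition \eqref{eq:AC}.

\end{document}
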